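\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Energy supercritical wave equations in the critical Lebesgue space:
radial scattering and nonradial blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{w}
\left\{\begin{array}{l}
(\partial_t^2-\Delta)u+\mu|u|^{p-1}u=0,\qquad(t,x)\in\R\times\R^3,\\[1ex]
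\vec u(0)=(u_0,u_1),\qquad \vec u=(u,\partial_tu),
\end{array}\right.
\end{equation}
with $p>5$ and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). Throughout,
\[
a=\frac2{p-1}\in\Big(0,\frac12\Big),\qquad m=\frac1a,\qquad q=\frac{3(p-1)}2,\qquad s_p=\frac32-a .
\]
The data lie in $\HH=\dot H^{s_p}\times\dot H^{s_p-1}$, and $T_+$ is the final time of existence.

Kenig and Merle \cite{KM} proved that a radial solution of the defocusing equation which stays bounded in $\HH$ is global and scatters. They compared this with the $L^\infty_tL^3_x$ theorem of Escauriaza--Seregin--\v Sver\'ak \cite{ESS} for Navier--Stokes. That theorem assumes no control of derivatives, and the counterpart of its hypothesis for \eqref{w} is a bound in the much larger scale invariant space
\[
\LL=L^q\times\dot W^{-1,q},\qquad \|f\|_{\dot W^{-1,q}}=\inf\{\|H\|_{L^q}:\ \operatorname{div}H=f\}.
\]
We show that $\HH$ can be replaced by $\LL$ for radial solutions, and that without symmetry it cannot.

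Our first result (Theorem \ref{main} and Corollary \ref{cmain}) holds for both signs and all $p>5$. If $u$ is radial, then
\begin{equation}\label{i1}
\sup_{0\le t<T_+}\|\vec u(t)\|_{\LL}<\infty\quad\Longrightarrow\quad T_+=\infty\ \text{ and $u$ scatters in }\HH .
\end{equation}
More precisely, suppose only that $u(t)$ is bounded in weak $L^q$, with no assumption on $\partial_tu$. Then either $u$ is global and scatters, or $T_+<\infty$ and, for all $t$ near $T_+$,
\begin{equation}\label{i2}
\|\vec u(t)\|_\LL\ge c\,|\log(T_+-t)|^{1/q}.
\end{equation}
In the focusing case this rate is attained (Remark \ref{sharp}).

Our second result (Theorem \ref{counter}) is that \eqref{i1} is false for nonradial solutions. For $\mu=-1$, every $p>5$ and every $\eps>0$, there are compactly supported data in $\HH$ for which
\begin{equation}\label{i3}
T_+<\infty,\qquad\sup_{0\le t<T_+}\|\vec u(t)\|_\LL<\infty,\qquad\sup_{0\le t<T_+}\|u(t)\|_{L^q}\le\eps .
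\end{equation}
This separates the wave equation from Navier--Stokes and from the supercritical heat equation. For the latter the critical Lebesgue norm is unbounded at every blow-up, by work of Miura--Takahashi \cite{MT} (see Mizoguchi--Souplet \cite{MS} for type I).

The theorem of \cite{KM} was extended by Killip--Vi\c san \cite{KV} to nonradial defocusing solutions with $p$ odd, and by Duyckaerts--Kenig--Merle \cite{DKM} to radial focusing solutions. Duyckaerts--Roy \cite{DR} showed that the $\HH$ norm of a nonscattering radial solution tends to infinity. The work closest to ours is that of Duyckaerts--Yang \cite{DY}, who proved the same for the weaker norm $\|r\partial_{t,r}u\|_{L^m(dr)}$. They raised the questions of lowering the regularity of the norm and of finding an explicit rate. Their norm contains a full derivative and is stronger than that of $\LL$. On the other hand, \cite{DR,DY} need a bound only along a sequence of times, whereas we need the weak $L^q$ bound at all times, so our theorem does not contain theirs. In higher dimensions, real defocusing solutions are now known to blow up \cite{CIP}.

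The proof of \eqref{i1} and \eqref{i2} uses no profile decomposition. We work with the one-dimensional equation for $ru$, as in \cite{KM}, and first deduce from the weak $L^q$ bound that $|u|\le Mr^{-a}$. Rescalings of $u$ then have limits without incoming radiation, and we prove a rigidity theorem for these. Here we borrow the use of vanishing final data from \cite{ESS}, the improvement from $r^{-a}$ to $r^{-1}$ decay from \cite{KM}, and the reduction to stationary solutions from \cite{DKM}. We also use Levine's concavity argument \cite{L} and a point selection in the spirit of \cite{PQS}.

The solution in \eqref{i3} looks, at scale $e^{-j}$, like a self-similar solution with Lorentz factor about $j^\theta$. Because of Lorentz contraction this scale contributes $j^{-\theta}$ to $\|u\|_{L^q}^q$, which is summable if $\theta>1$. The acceleration is supplied by a free wave that meets the solution head on, and whose $j$-th frequency piece has norm $O(j^{a\theta-1})$ in $\HH$. This is square summable if $a\theta<1/2$. The two conditions are compatible exactly when $p>5$. Self-similar solutions of the kind we use are due to Bizo\'n--Maison--Wasserman \cite{BMW}, Dai--Duyckaerts \cite{DD} and Kim \cite{Ki}. We reconstruct one because we need a nondegeneracy property. Modulation of the Lorentz parameter appears in \cite{MZ,DS}, and blow-up driven by radiation of limited regularity in \cite{KST}.

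Sections 2 to 5 treat radial solutions, and Sections 6 and 7 contain the construction. We do not know whether $\partial_tu$ can be dropped from \eqref{i1}, or whether \eqref{i3} can occur for smooth data or for $\mu=1$.

\section{The Cauchy Problem}

We use the following local theory, from \cite[Section 2]{KM}.

\begin{thm}\label{lwp}
Data in $\HH$ give a unique maximal solution $\vec u\in C([0,T_+);\HH)$ of the integral form of \eqref{w} with $u\in L^{4m}_{t,x}$ and $D^{1-a}u\in L^4_{t,x}$ on compact time intervals. On such intervals also $u\in L_t^{5m/2}L_x^{5m}$. If $u\in L^{4m}([0,T_+)\times\R^3)$, then $T_+=\infty$ and $u$ scatters, that is, $\|\vec u(t)-\vec v(t)\|_\HH\to0$ for a free wave $v$. Small data give global solutions. These, and all free waves, satisfy $\sup_t\|\vec u(t)\|_\HH+\|u\|_{L^{4m}(\R^4)}\lesssim\|\vec u(0)\|_\HH$.
\end{thm}

\begin{rem}[Finite speed of propagation]\label{fsp}
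Two solutions which lie in $L^{4m}$ on a truncated backward light cone, and have the same data on its base, agree in the cone. To see this, apply the $L^{4/3}\to L^4$ Strichartz estimate to their difference on thin time slices, using $|u|^{p-1}\in L^2_{t,x}$.
\end{rem}

From now until the end of Section 5, $u$ is a nonzero radial solution. Set
\[
w=ru,\qquad y=r^{a-1}|w|,\qquad \Pi=\frac{r^{-2a}y^{p+1}}{p+1},\qquad N=-\mu\,1_{[0,T_+)}(t)\,r^{1-p}|w|^{p-1}w .
\]
Then $\partial_t^2w-\partial_r^2w=N$ and $|N|\le r^{-1-a}y^p$. Extend $w$ oddly in $r$. By the one-dimensional Sobolev embedding, as in \cite[Section 3]{KM}, $\partial_rw$ and $\partial_tw$ are continuous in $t$ with values in $L^m(\R)$. Hence $y$ is continuous, and
\begin{equation}\label{y0}
y(t,r)\to0\text{ as $r\to0$ or $r\to\infty$, locally uniformly in }t\in[0,T_+).
\end{equation}
Let $g=(\partial_tw+\partial_rw)(0)\in L^m(\R)$ and $D(t,r)=\{(s,\rho):|r-\rho|<t-s<r+\rho\}$. For $r>0$, d'Alembert's formula reads
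\begin{equation}\label{rep}
w(t,r)=\frac12\int_{t-r}^{t+r}g+\frac12\iint_{D(t,r)}N=\int_0^rz(t-s,r-s)\,ds,
\end{equation}
where
\begin{equation}\label{z}
z(t,r)=(\partial_t+\partial_r)w(t,r)=g(t+r)+\int_0^\infty N(t-s,r+s)\,ds .
\end{equation}
We use \eqref{rep} to define $w$ for $t<0$ as well. There $y\le\|g\|_{L^m}$. The section of $D(t,r)$ at radius $\rho$ has length $2\min(r,\rho)$, and
\begin{equation}\label{min}
\int_0^\infty\min(r,\rho)\rho^{\beta-2}\,d\rho=\frac{r^\beta}{\beta(1-\beta)},\qquad0<\beta<1 .
\end{equation}

\begin{rem}[Energy]
The identity
\begin{equation}\label{en}
\partial_t\Big(\tfrac12w_t^2+\tfrac12w_r^2+\mu\Pi\Big)=\partial_r(w_tw_r)
\end{equation}
may be integrated over compact polygons in $[0,T_+)\times[0,\infty)$ with horizontal, vertical or characteristic sides, and the axis $r=0$ contributes nothing. Indeed $u\in L^{5m/2}_tL^{5m}_x$ gives $N\in L^1_tL^2_r$ locally, up to the axis. So the linear energy identity holds by approximation, and $Nw_t=-\mu\partial_t\Pi$.
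\end{rem}

\begin{lem}\label{crit}
There is $\eps_0=\eps_0(p)>0$ with the following property. Suppose that $y$ is bounded on $[0,T_+)\times(0,\infty)$ and that the subset where $y>\eps_0$ has finite measure for $r^{-2}\,dr\,dt$. Then $T_+=\infty$ and $u$ scatters.
\end{lem}

\begin{proof}
Fix $T<T_+$ and let $\|\cdot\|$ be the norm of $L^{4m}(r^{-2}dr\,dt)$ on $0<t<T$. Then $\|y\|$ is a constant multiple of $\|u\|_{L^{4m}((0,T)\times\R^3)}$. In \eqref{rep}, use Minkowski's inequality in $t$. Then use Young's inequality for $dr/r$, with the integrable kernel $\min(1,\rho/r)(\rho/r)^{-3a/4}$. This gives
\[
\|y\|\le C\|\vec u(0)\|_\HH+C\|y^p\|\le C(u)+C\eps_0^{p-1}\|y\|,
\]
with constants independent of $T$. Absorb the last term and apply Theorem \ref{lwp}.
\end{proof}

\section{Pointwise estimates for radial solutions}

For solutions bounded in $\HH$, the estimate below is the radial Sobolev inequality. In our setting it has to come from the equation.

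\begin{thm}\label{type1}
If $A=\sup_{0\le t<T_+}\|u(t)\|_{L^{q,\infty}}<\infty$, then $r^a|u|$ is bounded on $[0,T_+)\times(0,\infty)$.
\end{thm}

\begin{proof}
Since $p<q$, we have
\begin{equation}\label{mor}
\frac1R\int_{R/2}^{2R}y(t,r)^p\,dr\lesssim A^p,\qquad R>0,\quad 0\le t<T_+ .
\end{equation}
Let $G=\|g\|_{L^m}$, fix $T<T_+$, and put
\[
Z=\sup_{t\le T,\ r>0}r^a\int_0^\infty|N(t-s,r+s)|\,ds .
\]
This is finite by \eqref{y0}. By \eqref{rep}, $y\le G+2Z$ for $t\le T$. It is therefore enough to bound $Z$ independently of $T$.

Suppose that $t\le T$ and $y(t,r)\ge16G$. Then $y(t,r)\le3Z$, so $d=ry(t,r)/(16Z)$ is at most $r/4$. For $0\le s\le d$, \eqref{z} gives
\[
|w(t-s,r-s)-w(t,r)|\le Gr^{1-a}+2Zr^{-a}d\le\tfrac12|w(t,r)| .
\]
Thus $y(t-s,r-s)\ge\frac12y(t,r)>G$, and in particular $t-s>0$. We conclude that, for all $0\le t\le T$ and $r>0$,
\[
y(t,r)^{p+1}\lesssim G^{p+1}+\frac Zr\int_0^{\min(t,r/4)}y(t-s,r-s)^p\,ds .
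\]
Integrate this over a segment $\{t+r=\text{const},\ R\le r\le2R,\ 0\le t\le T\}$. The resulting double integral is over a region of duration $O(R)$ in which $R/2\le r\le 2R$. By \eqref{mor}, $R^{-1}\int y^{p+1}\,dr\lesssim G^{p+1}+ZA^p$ on the segment. H\"older's inequality and a dyadic sum in $R$ now yield
\[
Z\lesssim(G^{p+1}+ZA^p)^{p/(p+1)},
\]
and so $Z\lesssim G^p+A^{p^2}$.
\end{proof}

\section{Application, rescaling procedure}

We now state our result on radial solutions and set up its proof.

\begin{thm}\label{main}
Let $p>5$ and $\mu=\pm1$. Let $u$ be a radial solution of \eqref{w} with
\begin{equation}\label{weak}
\sup_{0\le t<T_+}\|u(t)\|_{L^{q,\infty}}<\infty .
\end{equation}
\begin{itemize}
\item[i)] If $T_+=\infty$, then $u$ scatters.
\item[ii)] If $T_+<\infty$, there is $c=c(u)>0$ such that $\|\vec u(t)\|_\LL\ge c|\log(T_+-t)|^{1/q}$ for all $t$ close to $T_+$.
\end{itemize}
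\end{thm}

\begin{cor}\label{cmain}
A radial solution which is bounded in $\LL$ on $[0,T_+)$ is global and scatters. The same holds if \eqref{weak} is satisfied and $\vec u$ is bounded in $\LL$ along one sequence of times tending to $T_+$.
\end{cor}

Assume \eqref{weak}. By Theorem \ref{type1} and \eqref{min}, formula \eqref{rep} defines $w$ on the whole half-plane $\R\times(0,\infty)$, and $y\le M$ there for some $M$. We say that a sequence $(t_n,\lambda_n)$ \emph{escapes} if it leaves every compact subset of this half-plane. Put
\[
w_n(t,r)=\lambda_n^{a-1}w(t_n+\lambda_nt,\lambda_nr),\quad g_n(s)=\lambda_n^ag(t_n+\lambda_ns),\quad I_n=\frac{(0,T_+)-t_n}{\lambda_n}.
\]
Define $y_n,\Pi_n,N_n,z_n$ accordingly. They satisfy \eqref{rep} and \eqref{z}.

\begin{lem}\label{lim}
Let $(t_n,\lambda_n)$ escape. Then $g_n\to0$ in $L^2_{loc}(\R)$. Along a subsequence, $I_n$ tends to an open interval $I_\infty$ (possibly empty), $w_n\to w_\infty$ locally uniformly in the half-plane, $y_\infty\le M$, and
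\begin{equation}\label{repinf}
w_\infty(t,r)=\frac12\iint_{D(t,r)}N_\infty,\qquad N_\infty=-\mu1_{I_\infty}(t)\,r^{1-p}|w_\infty|^{p-1}w_\infty .
\end{equation}
Moreover $z_n-g_n(t+r)$ is uniformly $O(r^{-a})$ and converges pointwise to
\begin{equation}\label{zinf}
z_\infty=(\partial_t+\partial_r)w_\infty=\int_0^\infty N_\infty(t-s,r+s)\,ds .
\end{equation}
\end{lem}

\begin{proof}
Since $\|g_n\|_{L^m}=\|g\|_{L^m}$ and $m>2$, it suffices to prove the first claim for $g\in C_c(\R)$. In that case $\int_{-L}^Lg_n^2\lesssim_L\min(\lambda_n^{2a},\lambda_n^{2a-1})$, and the integral is eventually zero if $\lambda_n$ is bounded and $|t_n|\to\infty$. The double integrals in \eqref{rep} are equicontinuous, because $|N_n|\le M^p\rho^{-1-a}$ and $(t,r)\mapsto1_{D(t,r)}\rho^{-1-a}$ is continuous into $L^1$. The rest follows from the Arzel\`a--Ascoli theorem and dominated convergence.
\end{proof}

\begin{rem}\label{trace}
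For $\varphi\in C_c^\infty(0,\infty)$, the functions $t\mapsto\int w_n\varphi\,dr$ have bounded second derivatives, by the equation. So they converge in $C^1_{loc}(\R)$. In particular $w_\infty$ has Cauchy data in $\mathcal D'(0,\infty)$ at each time.
\end{rem}

\section{Rigidity Theorem}

We first identify three situations in which the limit vanishes, and then finish the proof of Theorem \ref{main}.

\begin{thm}\label{rig}
There is $\eps_1=\eps_1(p)>0$ such that $w_\infty\equiv0$ in each of these cases:
\begin{itemize}
\item[a)] $t_n=T_+<\infty$, $\lambda_n\to0$, and the Cauchy data of $w_\infty$ vanish at $t=0$;
\item[b)] $T_+=\infty$, $t_n=0$ and $\lambda_n\to\infty$;
\item[c)] $I_\infty=\R$, and $y_\infty\le\eps_1$ for $r>1$.
\end{itemize}
\end{thm}

\begin{proof}[Proof in case a)]
In $r>0$, $w_\infty$ solves a one-dimensional wave equation with a locally bounded potential. Hence it vanishes for $r\ge|t|$. Fix $r_0>0$, and for $\alpha\le0$ let $d(\alpha)=\sup_{r\ge r_0}y_\infty(\alpha-r,r)$. By \eqref{zinf}, $|z_\infty(\alpha-r,r)|\le Cd(\alpha)r^{-a}$ for $r\ge r_0$. Integrating along outgoing rays up to the line $t+r=0$, we get $d(\alpha)\le Cr_0^{-1}\int_\alpha^0d$. So $d=0$. Thus $w_\infty=0$ for $t\in I_\infty=(-\infty,0)$, and then everywhere by \eqref{repinf}.
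\end{proof}

\begin{proof}[Proof in case b)]
Now $w_\infty=0$ for $t\le0$, and hence, as above, for $r\ge t$. Let $L>2t>0$. Integrating \eqref{en} over a trapezoid gives
\begin{multline*}
\int_0^{L-t}\Big(\tfrac12|\partial_{t,r}w_n|^2+\mu\Pi_n\Big)(t,r)\,dr\\
\le\frac14\int_{-L}^Lg_n^2+\int_0^L\Pi_n(0,r)\,dr+\int_0^t\Pi_n(s,L-s)\,ds .
\end{multline*}
The right side tends to $0$, since $\Pi_n\lesssim r^{-2a}$ and $2a<1$. Therefore $\partial_{t,r}w_\infty\in L^\infty_{t,loc}L^2_r$ and, for almost every $t>0$,
\[
\int_0^\infty\Big(\tfrac12|\partial_{t,r}w_\infty|^2+\mu\Pi_\infty\Big)dr\le0 .
\]
This settles the case $\mu=1$. If $\mu=-1$, let $J(t)=\int w_\infty^2\,dr$. We may test the equation against $w_\infty$, since a cutoff at $r\sim\delta$ produces an error $O(\delta^{1/2-a})$. We find
\[
J''=2\int\Big((\partial_tw_\infty)^2-(\partial_rw_\infty)^2+(p+1)\Pi_\infty\Big)\ge(p+3)\int(\partial_tw_\infty)^2 .
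\]
So $J$ is convex, $J(0)=0$, and $JJ''\ge\frac{p+3}4(J')^2$. If $J\not\equiv0$, then $\{J>0\}$ is a half-line $(t_0,\infty)$. On it $J^{-(p-1)/4}$ is concave, and it tends to $+\infty$ at $t_0$. This is impossible.
\end{proof}

\begin{proof}[Proof in case c)]
Let $b(r)=\sup_t|w_\infty(t,r)|\le Mr^{1-a}$. For $r\ge1$, \eqref{repinf} gives
\[
b(r)\le\int_0^\infty\min(r,\rho)\rho^{1-p}b(\rho)^p\,d\rho\le C+\eps_1^{p-1}\int_1^\infty\min(r,\rho)\rho^{-2}b(\rho)\,d\rho .
\]
Iterate this, using \eqref{min} with $\beta=1/4$ for the series and $\beta=1-a$ for the remainder. If $\eps_1$ is small we get $b(r)\lesssim r^{1/4}$. Since $p>4$, the first inequality then shows that $b$ is bounded. Thus
\begin{equation}\label{dec}
|w_\infty|\lesssim\min(r^{1-a},1),\qquad|z_\infty|\lesssim\min(r^{-a},r^{2-p}).
\end{equation}
It follows that $h(\tau)=\lim_{r\to\infty}w_\infty(\tau+r,r)$ exists uniformly in $\tau$, and that
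\[
B(\tau)=\int_0^\infty\Big(\tfrac12z_\infty^2+\mu\Pi_\infty\Big)(\tau+r,r)\,dr
\]
is bounded. Integrate \eqref{en} for $w_n$ over $\{\tau_1<t-r<\tau_2,\ r<R\}$, and use $w_tw_r\le\frac12z^2-\frac12w_t^2$ on $r=R$. Letting $n\to\infty$ and then $R\to\infty$, we obtain by lower semicontinuity
\begin{equation}\label{bondi}
\frac12\int_{\tau_1}^{\tau_2}h'(\tau)^2\,d\tau\le B(\tau_1)-B(\tau_2).
\end{equation}
In particular $h'\in L^2(\R)$.

We claim that any solution $W$ of \eqref{repinf} with $I_\infty=\R$ which satisfies \eqref{dec}, and whose function $h$ is constant, is zero. Fix $s$ and let $d(r)=\sup_t|W(t+s,r)-W(t,r)|$. Integrating \eqref{zinf} from $r=\infty$ gives $d(r)\lesssim\int_r^\infty\rho^{2-p}d(\rho)\,d\rho$, so $d=0$. Hence $W=W(r)$ solves $W''=\mu r^{1-p}|W|^{p-1}W$. Multiply by $W$ and by $rW'$. The boundary terms vanish by \eqref{dec}, and we get
\[
\int(W')^2=-\mu\int r^{1-p}|W|^{p+1}=-\mu\,\frac{2(p-2)}{p+1}\int r^{1-p}|W|^{p+1}.
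\]
As $p\ne5$, $W=0$. This proves the claim.

Now let $|\tau_k|\to\infty$. As in Lemma \ref{lim}, a subsequence of $w_\infty(\cdot+\tau_k,\cdot)$ converges to a solution of \eqref{repinf} satisfying \eqref{dec}. Its function $h$ is constant, because $h'\in L^2$. By the claim this limit is zero, so $B(\tau_k)\to0$ by dominated convergence. Thus $B(\pm\infty)=0$. By \eqref{bondi}, $h$ itself is constant, and the claim applies to $w_\infty$.
\end{proof}

The convergence in Lemma \ref{lim} says nothing near $r=0$. Case c) supplies the missing information.

\begin{lem}\label{core}
In cases a) and b), $y_n\to0$ uniformly on $J\times(0,1]$ for every compact interval $J\subset I_\infty$.
\end{lem}

\begin{proof}
Let $J'\subset I_\infty$ be a compact interval containing $J$ in its interior. If the lemma fails, there is $0<\eps\le\eps_1$ such that, along a subsequence, the set
\[
\mathcal A_n=\{(t,r)\in J'\times(0,1]:\ y_n(t,r)\ge\eps\}
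\]
meets $J\times(0,1]$. It is compact by \eqref{y0}, and $\delta_n=\max_{\mathcal A_n}r\to0$ because $w_\infty=0$. Let $(s_n,r_n)$ maximize $r-\delta_n^{1/2}\operatorname{dist}(t,J)$ on $\mathcal A_n$. Then $\operatorname{dist}(s_n,J)\le\delta_n^{1/2}$, and
\[
r\le r_n+\delta_n^{1/2}|t-s_n|\qquad\text{on }\mathcal A_n .
\]
The sequence $(t_n+\lambda_ns_n,\lambda_nr_n)$ escapes. A limit associated with it has $I_\infty=\R$, $y_\infty\le\eps$ for $r>1$, and $y_\infty(0,1)\ge\eps$. This contradicts case c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
i) Suppose that $y(s_n,r_n)>\eps_0$ with $s_n\to\infty$. Take $t_n=0$ and $\lambda_n=s_n+r_n$. By case b), $(s_n,r_n)/\lambda_n\to(1,0)$, and this contradicts Lemma \ref{core}. In view of \eqref{y0}, the set in Lemma \ref{crit} lies in some $[0,t_0]\times[r_0,\infty)$. Hence $u$ scatters.

ii) We first show that case a) never occurs. Suppose it does. Let $S_n(t)$ be the supremum of $y_n$ on $[-3,t]\times(0,1]$. It is continuous on $[-1,0)$, and $S_n(-1)\to0$ by Lemma \ref{core}. If $-1\le t<0$ and $r\le1$, the part of $D(t,r)$ where $\rho\le1$ lies in $-3<s<t$. So \eqref{rep} gives
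\[
S_n(t)\le S_n(-1)+\|g_n\|_{L^m(-2,1)}+\int_1^\infty\sup_{|s|\le\rho+2}y_n(s,\rho)^p\frac{d\rho}{\rho^{1+a}}+CS_n(t)^p .
\]
The first three terms tend to $0$. By continuity, $\sup_{t<0}S_n(t)\to0$. Together with \eqref{y0}, this shows that $y\le\eps_0$ on some $[0,T_+)\times(0,r_0)$. Lemma \ref{crit} then gives $T_+=\infty$, a contradiction.

Choose radial functions $\psi_i\in C_c^\infty(\R^3\setminus\{0\})$, $i\ge1$, which separate radial distributions on $\R^3\setminus\{0\}$, and let
\[
\Theta_k(t,\lambda)=\sum_{i\le k}\Big(\lambda^{a-3}|\jb{u(t),\psi_i(\cdot/\lambda)}|+\lambda^{a-2}|\jb{\partial_tu(t),\psi_i(\cdot/\lambda)}|\Big).
\]
There is a $k$ such that $\Theta_k(t,\lambda)\ge1/k$ whenever $0<k(T_+-t)\le\lambda\le1/k$. Otherwise, by Remark \ref{trace}, a sequence of counterexamples would put us in case a). If $\partial_tu(t)=\operatorname{div}H$, H\"older's inequality gives, for these $\lambda$,
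\[
\int_{\lambda/C<|x|<C\lambda}\big(|u(t)|^q+|H|^q\big)\,dx\ge c,
\]
with $c,C$ independent of $t$ and $\lambda$. Summing over dyadic $\lambda$ proves ii).
\end{proof}

\section{Nonradial blow-up, Part 1}

The last two sections prove the following theorem.

\begin{thm}\label{counter}
Let $p>5$, $\mu=-1$ and $\eps>0$. There are compactly supported data in $\HH$ whose solution has $T_+<\infty$, is bounded in $\LL$ on $[0,T_+)$, and satisfies $\|u(t)\|_{L^q}\le\eps$ on $[0,T_+)$.
\end{thm}

This section contains the linear theory around a fixed self-similar solution. The radial notation above is no longer in force. We write $z=(t,x)=(t,x_1,x')$, with Euclidean norm $|z|$, and $r=|x|$, $\xi=t-x_1$, $\eta=t+x_1$, $\Box=\partial_t^2-\Delta$. The Lorentz boosts
\[
L_\beta:(\xi,\eta,x')\mapsto(e^\beta\xi,e^{-\beta}\eta,x')
\]
have generator $\Lambda=-x_1\partial_t-t\partial_1$ and satisfy $|\partial_\beta\log|L_\beta z||\le1$. We work on $\Gamma=\{t\le|x|\}\setminus\{0\}$. Backward cones from points of $\Gamma$ stay in $\overline\Gamma$, so the retarded propagator
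\[
EF(t,x)=\int_0^\infty\frac1{4\pi s}\int_{|y-x|=s}F(t-s,y)\,dS(y)\,ds
\]
acts on functions on $\Gamma$. It is positive and commutes with boosts and rotations. We write $F\in\WW^{k,b}$ if $\|F(t)\|_{H^k(B(x,1))}\lesssim|(t,x)|^{-b}$ for all $t\le-1$ and all $x$.

\begin{lem}\label{E}
i) If $b\ge0$, $0<c<1-b$ and $N\ge0$, then
\[
E\big(\jb{\log|z|}^N|z|^{b-c-2}|\eta|^{-b}\big)\lesssim\jb{\log|z|}^N|z|^{-c}.
\]
If $F$ is bounded by the weight on the left and continuous where $\eta\neq0$, then $EF$ is continuous on $\Gamma$.

ii) If $k\in\{0,1\}$, $b>0$ and $F\in\WW^{k,b+2}$, then $EF\in\WW^{k+1,b}$ and $\partial_tEF\in\WW^{k,b}$.
\end{lem}

\begin{proof}
i) On a sphere of radius $s$ at a fixed time, the set $|\eta|<\delta$ has area at most $4\pi s\delta$. The part of the sphere in the unit ball has area $O(\min(1,s^2))$. So the integral of $|\eta|^{-b}$ over that part is $O(\min(s^b,s^{2-b}))$. It follows that $E(1_{|z|\le1}|\eta|^{-b})\lesssim\jb z^{b-1}$. By scaling, the dyadic shell of radius $R$ contributes at most $C\jb{\log R}^NR^{-c}\min(1,R/|z|)^{1-b}$, and we sum in $R$. Varying $b$ and $c$ slightly shows that $EF$ is a locally uniform limit of functions $EF_j$ with $F_j\in C_c(\Gamma)$.

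ii) By Huygens' principle, $F(t-s)$ affects $B(x,1)$ at time $t$ only through a shell covered by $O(\jb s^2)$ unit balls. These lie at distance $\gtrsim|z|+s$ from the space-time origin. The energy estimate and $\dot H^1\subset L^6$ bound the norms in question by $C\int_0^\infty\jb s(|z|+s)^{-b-2}ds\lesssim|z|^{-b}$.
\end{proof}

\begin{lem}\label{U}
There is a positive radial function $U\in C(\Gamma)$, homogeneous of degree $-a$ and smooth in the interior of $\Gamma$, with the following properties. Put $V=pU^{p-1}$.
\begin{itemize}
\item[i)] $U=E(U^p)$, $\Lambda U\in C(\Gamma)$, and $|\Lambda U|+|\Lambda^2U|\lesssim|z|^{-a}$.
\item[ii)] Let $Y$ be a spherical harmonic of degree $l\ne1$. If $\phi=r^{-a}\psi(t/r)Y(x/r)$ solves $\Box\phi=V\phi$ in the cone $r<-t$, is bounded near the axis and is smooth up to $r=-t$, then $\phi=0$.
\end{itemize}
\end{lem}

\begin{proof}
For $U=r^{-a}G(\tau)$, $\tau=t/r$, the equation $\Box U=U^p$ becomes
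\begin{equation}\label{G}
(1-\tau^2)G''-2a\tau G'=F(G):=G^p-a(1-a)G .
\end{equation}
Let $G_*$ be the positive zero of $F$. We match two families of solutions at $\tau=-e^{s_0}$, with $s_0$ large.

The first family is given by $G(-1)=c$ and the Volterra equation
\[
G'(\tau)=(1-\tau)^{-a}\int_0^1s^{a-1}(1-\tau_s)^{a-1}F(G(\tau_s))\,ds,\qquad\tau_s=-1+s(1+\tau).
\]
For $c$ near $G_*$ it has a solution $G^c$ on $[-e^{s_0},1]$, close to $G_*$ and smooth in $(c,\tau)$ for $\tau<1$. Both $(1-\tau)^aG'$ and, by \eqref{G}, $(1-\tau)^{1+a}G''$ are bounded.

For the second family put $\tau=-e^{-s}$, $s<0$. Then \eqref{G} reads
\begin{equation}\label{Gs}
(1-e^{2s})(G_{ss}+G_s)-2aG_s+F(G)=0 .
\end{equation}
The functions $G_\alpha(s)=e^{a(s+\alpha)}Q(e^{s+\alpha};e^{-2\alpha})$ give solutions that are smooth on the axis. Here $Q(\rho;\delta)$, which is smooth in both variables, solves
\[
(1-\delta\rho^2)Q''+\Big(\frac2\rho-2(a+1)\delta\rho\Big)Q'-a(a+1)\delta Q+Q^p=0,\quad Q(0)=1,\ Q'(0)=0 .
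\]
The function $\mathcal G(s)=e^{as}Q(e^s;0)$ solves $\mathcal G''+(1-2a)\mathcal G'+F(\mathcal G)=0$. Its energy $\frac12(\mathcal G')^2+\int_0^{\mathcal G}F$ decreases strictly from $0$. Hence $\mathcal G>0$ and $(\mathcal G,\mathcal G')\to(G_*,0)$. The eigenvalues $\lambda,\bar\lambda$ at this equilibrium solve $\lambda^2+(1-2a)\lambda+2(1-a)=0$, so $\operatorname{Re}\lambda<0$ and $\operatorname{Im}\lambda\ne0$. Identify $(G-G_*,G_s)$ linearly with $X\in\C$ so that \eqref{Gs} becomes
\[
X_s=\lambda X+R(s,X),\qquad R(s,0)=0,\qquad|D_XR|\lesssim|X|+e^{2s},
\]
for $s\le-1$ and $X$ small. Let $X_\alpha$, $X^c$ and $\mathcal X$ correspond to $G_\alpha$, $G^c$ and $\mathcal G$.

At $s=s_0-\alpha$, the pair $(X_\alpha,\partial_\alpha X_\alpha)$ tends to $(\mathcal X(s_0),\mathcal X'(s_0))$ as $\alpha\to\infty$. For $s_0$ large, $\mathcal X(s_0)$ is small and nonzero, and $\mathcal X'(s_0)/\mathcal X(s_0)$ is close to $\lambda$. On $[s_0-\alpha,-s_0]$, $|X_\alpha|$ decays exponentially, and
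\[
|\partial_s\log(\partial_\alpha X_\alpha/X_\alpha)|\lesssim|X_\alpha|+e^{2s}
\]
has small integral. So, for a fixed large $s_0$, $\partial_\alpha\log X_\alpha(-s_0)$ is close to $\lambda$ for all large $\alpha$. Thus $X_\alpha(-s_0)$ spirals into $0$, at an angle to the radial direction which is bounded away from zero. The curve $c\mapsto X^c(-s_0)$ passes through $0$ with nonzero tangent, since $\partial_cG^c$ is a nonzero solution of a linear equation. The spiral therefore crosses it transversally at points arbitrarily near $0$. One such crossing defines a positive $U$.

The statements on $\Lambda U$ and $\Lambda^2U$ follow from $\Lambda\tau=-(1-\tau^2)x_1/r$ and the bounds on $G',G''$. The difference $d=U-E(U^p)$ is a radial free wave in the interior of $\Gamma$. So $(\partial_t+\partial_r)(rd)$ is a function of $t+r$, homogeneous of degree $-a$. By Lemma \ref{E} ii) this function is locally $H^1$ near $0$, so it vanishes. Integrating from the axis gives $d=0$.

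We turn to ii). If $l=0$, then $\psi$ is a multiple of both $\partial_\alpha G_\alpha$ and $\partial_cG^c$, and it vanishes by transversality. For $l\ge2$ write $t=-\rho\cosh s$, $r=\rho\sinh s$, $U=\rho^{-a}W(s)$ and $\phi=\rho^{-a}f(s)Y$. With $S=\sinh^2s$,
\[
(SW')'=-S\big(a(2-a)W+W^p\big),\qquad(Sf')'=\big(l(l+1)-S(a(2-a)+pW^{p-1})\big)f .
\]
Hence $f_1=-W'$ is positive, and it solves the second equation with $l=1$. If $f\neq0$, we may assume that $f\sim s^l$ at $0$. The Wronskian $\omega=S(f'f_1-ff_1')$ satisfies $\omega(0)=0$ and $\omega'=(l(l+1)-2)ff_1$. So $f/f_1$ and $\omega$ remain positive and increasing. But $f$ and $f_1$ are both $\cosh^{-a}s$ times a function of $\tanh s$ that is smooth up to $1$. This forces $\omega=O(e^{-2as})$, a contradiction.
\end{proof}

Let $K\phi=E(V\phi)$. Differentiating $U\circ L_\beta=E((U\circ L_\beta)^p)$ gives $(I-K)\Lambda U=0$. For $\operatorname{Re}\zeta=a$, define
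\[
X_\zeta=\{\phi\in C(\Gamma;\C):\ \phi(ez)=e^{-\zeta}\phi(z)\},\qquad\|\phi\|=\sup|z|^a|\phi| .
\]
For a spherical harmonic $Y$ of degree $l$, let $H_{\zeta,Y}\subset X_\zeta$ consist of the functions of the form $r^{-\zeta}\psi(t/r)Y(x/r)$. The operator $K$ is bounded on $X_\zeta$ and preserves $H_{\zeta,Y}$. The latter space contains the free wave
\begin{equation}\label{P}
P_{\zeta,Y}=\int_{S^2}|t+x\cdot\omega|^{-\zeta}Y(\omega)\,d\omega=2\pi r^{-\zeta}Y\Big(\frac xr\Big)\int_{-1}^1\Big|\frac tr+s\Big|^{-\zeta}\mathsf P_l(s)\,ds,
\end{equation}
where $\mathsf P_l$ is the Legendre polynomial.

\begin{lem}\label{fred}
$K^3$ is compact on $X_\zeta$, so $I-K$ is Fredholm of index zero on every closed invariant subspace. Moreover
\[
H_{\zeta,Y}=(I-K)H_{\zeta,Y}+\C P_{\zeta,Y}.
\]
If $\zeta=a$ and $l\ne1$, the last summand can be omitted.
\end{lem}

\begin{proof}
Let $K_R$ be $K$ with $V$ cut off to $1/R<|z|<R$. By Lemma \ref{E} i), with $c$ on either side of $a$, we have $K_R^3\phi\to K^3\phi$ on $1\le|z|\le e$, uniformly for $\|\phi\|\le1$. The functions $K_R\phi$ are bounded in $H^1_{loc}$, hence precompact in $L^1_{loc}$. The kernel of $E^2$ is $\frac1{8\pi}1_{t>|x|}$, so $K_R^2$ maps $L^1_{loc}$ continuously into the bounded functions. Thus $K^3$ is compact.

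On $H_{\zeta,Y}$, the equation $\Box\phi=V\phi$ reads
\[
(1-\tau^2)\psi''-2\zeta\tau\psi'+\big(\zeta(1-\zeta)+l(l+1)-pG^{p-1}\big)\psi=0 .
\]
In $\tau<-1$, the solutions with $\phi$ bounded near the axis form a line. At $\tau=-1$ the Frobenius exponents are $0$ and $1-\zeta$. So a solution which is $H^2$ up to $-1$ from one side is a multiple of the smooth one there, and the latter does not vanish at $-1$.

Suppose that $\phi\in H_{\zeta,Y}$ and $\phi-K\phi\in\C P_{\zeta,Y}$. For $t\le-1$ we have $|\nabla P_{\zeta,Y}|\lesssim|z|^{-1}|t+r|^{-a}$, so $P_{\zeta,Y}\in\WW^{1,a}$. Two applications of Lemma \ref{E} ii) give $K\phi\in\WW^{2,a}$.

In particular, an element of the kernel of $I-K$ is smooth across $\tau=-1$ and is determined by its values in $\tau<-1$. So the kernel in $H_{\zeta,Y}$ has dimension at most one. By Lemma \ref{U} ii) it is trivial if $\zeta=a$ and $l\ne1$. It remains to show that $P_{\zeta,Y}$ is not in the range when there is a kernel element $\phi_0\ne0$. If $\phi-K\phi=P_{\zeta,Y}$, then $\Box\phi=V\phi$, so $\phi$ is a multiple of $\phi_0$ in $\tau<-1$. Then $P_{\zeta,Y}$ is $H^2$ up to $\tau=-1$ from that side. This is false, because \eqref{P} contains a nonzero multiple of $|1+\tau|^{1-\zeta}$.
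\end{proof}

Our first use of this lemma shows that, to first order, the plane wave $P=|\eta|^{-a}$ is enough to make the boost drift.

\begin{cor}\label{drift}
There are $c_*\in\R$ and a real $U_1\in C(\Gamma)$, homogeneous of degree $-a$, such that $\Psi=U_1-\log|z|\,\Lambda U+c_*P$ satisfies
\begin{equation}\label{Psi}
\Psi=c_*P+K\Psi .
\end{equation}
Moreover $|U_1\circ L_\beta-U_1|\lesssim|\beta|e^{a|\beta|}|z|^{-a}$.
\end{cor}

\begin{proof}
Let $H$ be the space of continuous functions on $\Gamma$ which are homogeneous of degree $-a$ and invariant under rotations of $x'$. We must solve
\[
(I-K)U_1=c_*KP+J,\qquad J=(I-K)(\log|z|\,\Lambda U).
\]
By Lemma \ref{E} i), $KP\in H$. Also $J\in H$, because $(I-K)\Lambda U=0$. The spaces $H_{a,Y}$ with $Y$ zonal span a dense subspace of $H$. By Lemma \ref{fred}, the closed subspace $(I-K)H$ contains all of them with $l\ne1$, and together with $P_{a,\omega_1}$ it spans $H$. The degree one component $P^{(1)}$ of $P$ is a nonzero multiple of $P_{a,\omega_1}$. Modulo $(I-K)H$ we have $KP\equiv KP^{(1)}\equiv P^{(1)}$. So the equation is solvable, and we take real parts.

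For the last claim we may assume $|\beta|\le1$. Compose the equation with $L_\beta$, and use Lemma \ref{U} i) and $P\circ L_\beta=e^{a\beta}P$. For $d=U_1\circ L_\beta-U_1$ this gives $\|(I-K)d\|\lesssim|\beta|$. The pairing of $d$ with a fixed test function in the interior of $\Gamma$ is also $O(\beta)$. Finitely many such pairings separate the kernel of $I-K$, so $\|d\|\lesssim|\beta|$.
\end{proof}

Our second use is to invert $I-K$ modulo free waves. Let $\mathcal S$ be the space of free waves whose data have Fourier transforms in $C_c^\infty(\R^3\setminus\{0\})$. Such waves are $O(\jb z^{-1})$. So, for $h\in\mathcal S$ or $h\in C_c(\Gamma)$,
\[
h^\zeta(z)=\sum_{k\in\Z}e^{k\zeta}h(e^kz)
\]
defines an element of $X_\zeta$. A Littlewood--Paley decomposition in base $e$ gives $|s|^{-\zeta}=\sum_ke^{k\zeta}\varphi(e^ks)$ with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. Hence
\begin{equation}\label{LP}
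P_{\zeta,Y}=h^\zeta,\qquad h=\int_{S^2}\varphi(t+x\cdot\omega)Y(\omega)\,d\omega\in\mathcal S .
\end{equation}

\begin{pp}\label{inv}
There are finitely many real $h_i\in\mathcal S$ and a linear map $f\mapsto(\phi,(c_{ik}))$, defined for real $f\in C(\Gamma)$ supported in $|\log|z||\le2$, such that $\phi\in C(\Gamma)$ and $c_{ik}$ are real,
\[
(I-K)\phi=f+\sum_i\sum_{k\in\Z}c_{ik}e^{ak}h_i(e^kz),
\]
and, for every $N$,
\[
|\phi|\le C_N\|f\|_\infty|z|^{-a}\jb{\log|z|}^{-N},\qquad|c_{ik}|\le C_N\|f\|_\infty\jb k^{-N}.
\]
\end{pp}

\begin{proof}
Let $\zeta=a+\mathrm i\vartheta$. Both $X_\zeta$ and $h^\zeta$ depend only on $\vartheta\in\R/2\pi\Z$. By Fourier series in $\log|z|$ and spherical harmonics, the spaces $H_{\zeta',Y}$ with $\zeta'\in\zeta+2\pi\mathrm i\Z$ span a dense subspace of $X_\zeta$. The range of $I-K$ is closed and of finite codimension. So Lemma \ref{fred} and \eqref{LP} provide finitely many $h_i\in\mathcal S$, which we may take real, such that
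\[
T_\vartheta(\phi,c)=(I-K)\phi-\sum_ic_ih_i^\zeta
\]
maps onto $X_\zeta$. Identify $X_\zeta$ with $X_a$, locally in $\vartheta$, through multiplication by $|z|^{\mathrm i\vartheta}$. By Lemma \ref{E} i), $T_\vartheta$ is then smooth in $\vartheta$. Surjectivity is an open condition and the circle is compact, so one finite family $\{h_i\}$ serves for all $\vartheta$. A surjective Fredholm family has smooth local right inverses, and a partition of unity in $\vartheta$ joins them into a smooth periodic one.

Apply this right inverse to $f^\zeta$, obtaining $(\phi_\vartheta,c(\vartheta))$, and average over $\vartheta$. The average of $f^\zeta$ is $f$, so we get the stated equation, with $\phi$ the average of $\phi_\vartheta$. The numbers $c_{ik}$, and $e^{ak}\phi(e^kz)$ for $1\le|z|\le e$, are Fourier coefficients of the smooth functions $c_i(\vartheta)$ and $\phi_\vartheta(z)$. This gives the decay. Finally take real parts.
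\end{proof}

\section{Nonradial blow-up, Part 2}

We now let the boost depend on the scale. Since $a<1/2$, we can fix
\[
1<\theta<\frac3{2(1+a)},\qquad\kappa=1-2a\theta,\qquad\nu=1+\kappa .
\]
These satisfy
\begin{equation}\label{par}
0<\kappa<1-2a,\qquad2\nu-2\theta(1-a)>1 .
\end{equation}
Let $n_0$ be large. Until $n_0$ is fixed, constants do not depend on it, and $o(1)$ refers to $n_0\to\infty$. Put
\[
n(\sigma)=(n_0^2+\sigma^2)^{1/2},\qquad\chi(\sigma)=\theta\log n(\sigma),
\]
so that $|\chi'|\le\theta/n\le1/2$ and $|\chi''|\lesssim n^{-2}$. For $z\ne0$, the function $\sigma\mapsto\sigma+\log|L_{\chi(\sigma)}z|$ has derivative at least $1/2$. Call its zero $\sigma(z)$, and set
\[
\Phi(z)=L_{\chi(\sigma(z))}z,\qquad\varrho(z)=|\Phi(z)|=e^{-\sigma(z)}.
\]
When written without arguments, $\sigma$ and $n$ stand for $\sigma(z)$ and $n(\sigma(z))$.

To freeze the boost at a scale $\sigma_0$, use the variable $z'=e^{\sigma_0}L_{\chi(\sigma_0)}z$ and write $\tilde f(z')=e^{-a\sigma_0}f(z)$. This change commutes with $f\mapsto E(f^p)$. Let $\beta=\chi(\sigma)-\chi(\sigma_0)$, $\delta=\chi'(\sigma_0)$ and $\bar n=n(\sigma_0)$. Then $e^{\sigma_0}\Phi(z)=L_\beta z'$, so
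\[
\big|\sigma-\sigma_0+\log|z'|\big|\le|\beta|\le\tfrac12|\sigma-\sigma_0| .
\]
Also $(n/\bar n)^{\pm1}\le1+|\sigma-\sigma_0|$. Writing $\mathcal M$ for any expression $C\jb{\log|z'|}^C$, we deduce
\begin{equation}\label{frz}
\begin{gathered}
e^{|\beta|}+(n/\bar n)^{\pm1}\le\mathcal M,\qquad|\chi'(\sigma)-\delta|\le\mathcal M\bar n^{-2},\\
\big|\beta+\delta\log|z'|\big|\le\mathcal M\bar n^{-2}.
\end{gathered}
\end{equation}
A given point has $|z'|=1$ if we freeze at its own scale. So Lemma \ref{E} i) yields
\begin{equation}\label{Ew}
E(n^{-s}\varrho^{-a-2})\lesssim n^{-s}\varrho^{-a},\qquad s\in\{0,\nu\}.
\end{equation}
Let $\mathcal Z$ be the space of real $f\in C(\Gamma)$ with $\|f\|_{\mathcal Z}=\sup n^\nu\varrho^a|f|<\infty$.

\begin{lem}\label{app}
There is a free wave $v$, with $\|\vec v(0)\|_\HH=o(1)$, such that
\[
u_*=U\circ\Phi+\chi'(\sigma)\,U_1\circ\Phi+v
\]
satisfies $|u_*-U\circ\Phi|\lesssim n^{-\kappa}\varrho^{-a}$, and $e_*=v+E(u_*^p)-u_*$ satisfies $\|e_*\|_{\mathcal Z}\lesssim1$.
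\end{lem}

\begin{proof}
Let $P_0$ be the multiple of the radial wave $P_{a,1}$ which equals $P$ on the null line $\xi=0$, $x'=0$. By \eqref{LP}, $P_0=h^a$ for a real $h\in\mathcal S$. Define
\[
v(z)=\sum_{j\in\Z}c(j)e^{aj}h(e^jz),\qquad c=c_*\chi'e^{a\chi}.
\]
We have $|c|\lesssim n^{a\theta-1}$ and $|c'|\lesssim n^{a\theta-2}$. By orthogonality, $\|\vec v(0)\|_\HH^2\lesssim\sum_jn(j)^{-1-\kappa}=o(1)$. Since $|h|\lesssim\jb z^{-1}$ and $|\sigma+\log|z||\le\theta\log n$,
\[
|v-c(\sigma)P_0|\lesssim n^{a\theta-2}(\log n)\,|z|^{-a}.
\]
Let $\hat\eta=n^{-\theta}\eta$ be the $\eta$ coordinate of $\Phi(z)$. Then $|z|\gtrsim\max(n^{-\theta}\varrho,n^\theta|\hat\eta|)$, and so
\begin{equation}\label{v1}
|v|\lesssim n^{a\theta-1}|z|^{-a}\lesssim\min\big(n^{-\kappa}\varrho^{-a},\ n^{-1}|\hat\eta|^{-a}\big).
\end{equation}
This gives the bound on $u_*-U\circ\Phi$. In particular $u_*>0$.

By \eqref{P}, $P_0$ is H\"older continuous of order $1-a>\kappa$ away from the origin. As $|\xi|+|x'|\lesssim\varrho$, we get $|P_0-P|\lesssim|\eta|^{-a}(\varrho/|\eta|)^\kappa$. Also $c(\sigma)P=c_*\chi'(\sigma)P\circ\Phi$ and $|\hat\eta|\lesssim\varrho$. Therefore
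\begin{equation}\label{v2}
|v-c_*\chi'(\sigma)P\circ\Phi|\lesssim\big(n^{-2}\log n+n^{-1-\theta\kappa}\big)\varrho^\kappa|\hat\eta|^{-a-\kappa}\lesssim n^{-\nu}\varrho^\kappa|\hat\eta|^{-a-\kappa}.
\end{equation}

Fix $z_0\in\Gamma$ and freeze at $\sigma_0=\sigma(z_0)$. Let $\eta'$ be the $\eta$ coordinate of $z'$. Expand $U\circ L_\beta$ to first order in $\beta$, and use Corollary \ref{drift}, \eqref{frz}, \eqref{v1} and \eqref{v2}. As functions of $z'$,
\begin{align*}
|\tilde u_*-U-\delta\Psi|&\le\mathcal M\bar n^{-\nu}|z'|^\kappa|\eta'|^{-a-\kappa},\\
|\tilde u_*-U|&\le\mathcal M\min\big(\bar n^{-\kappa}|z'|^{-a},\ \bar n^{-1}|\eta'|^{-a}\big).
\end{align*}
Apply Taylor's formula, estimating $|\tilde u_*-U|^2$ by the product of the last two bounds. We get
\[
|\tilde u_*^p-U^p-\delta V\Psi|\le\mathcal M\bar n^{-\nu}|z'|^{\kappa-2}|\eta'|^{-a-\kappa}.
\]
By \eqref{par}, Lemma \ref{E} i) applies with $b=a+\kappa$ and $c=a$. At the point $z_0'$ we have $|z_0'|=1$ and $\beta=0$, so \eqref{Psi} gives
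\[
E(\tilde u_*^p)=U+\delta K\Psi+O(\bar n^{-\nu})=U+\delta U_1+O(\bar n^{-\nu})=\tilde u_*-\tilde v+O(\bar n^{-\nu}).
\]
This is the bound on $e_*$ at $z_0$.
\end{proof}

\begin{lem}\label{right}
For $n_0$ large there are linear maps $\mathcal R$, from $\mathcal Z$ to $\mathcal Z$, and $\mathcal Q$, from $\mathcal Z$ to the free waves with data in $\HH$, such that $\|\mathcal R\|\lesssim1$, $\|\mathcal Q\|=o(1)$ and
\[
\mathcal Rf-E\big((V\circ\Phi)\mathcal Rf\big)=f+\mathcal Qf\qquad\text{on }\Gamma .
\]
\end{lem}

\begin{proof}
Let $\|f\|_{\mathcal Z}\le1$. With a fixed partition of unity write $f=\sum_jf_j$, where $|\sigma-j|\le1$ on the support of $f_j$. Freeze at $\sigma_0=j$ and apply Proposition \ref{inv}. We obtain
\[
\phi_j-E\big((V\circ L_{\chi(j)})\phi_j\big)=f_j+\sum_{i,k}c_{ijk}h_{ijk},\qquad h_{ijk}=e^{a(j+k)}h_i(e^{j+k}L_{\chi(j)}z).
\]
By \eqref{frz} and Lemma \ref{U} i), for every $N$,
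\begin{gather*}
|c_{ijk}|\lesssim_Nn(j)^{-\nu}\jb k^{-N},\qquad|\phi_j|\lesssim_Nn^{-\nu}\varrho^{-a}\jb{\sigma-j}^{-N},\\
|V\circ\Phi-V\circ L_{\chi(j)}|\lesssim n_0^{-1}\varrho^{-2}\jb{\sigma-j}^C.
\end{gather*}
The sums $\phi=\sum\phi_j$ and $h=\sum c_{ijk}h_{ijk}$ converge locally uniformly on $\Gamma$. We have $\|\phi\|_{\mathcal Z}\lesssim1$ and, by \eqref{Ew},
\begin{equation}\label{almost}
\big\|\phi-E((V\circ\Phi)\phi)-f-h\big\|_{\mathcal Z}\lesssim n_0^{-1}.
\end{equation}

The spatial frequencies of $h_i\circ L_{\chi(j)}$ lie between $C^{-1}n(j)^{-\theta}$ and $Cn(j)^\theta$. The $\dot H^{1/2}\times\dot H^{-1/2}$ norm of a free wave is Lorentz invariant, and $s_p-\frac12=1-a$. Hence $\|\vec h_{ijk}(0)\|_\HH\lesssim n(j)^{\theta(1-a)}$. For fixed $i$ and $k$, the frequency support of $h_{ijk}$ meets $O(\log n(j))$ of the others. So, by \eqref{par},
\[
\|\vec h(0)\|_\HH^2\lesssim\sum_jn(j)^{-2\nu+2\theta(1-a)}\log n(j)=o(1).
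\]
A Neumann series removes the error in \eqref{almost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
\emph{Step 1: a solution on $\Gamma$.} Consider the equation
\[
\phi=\mathcal R\Big(e_*+E\big((u_*+\phi)^p-u_*^p-(V\circ\Phi)\phi\big)\Big).
\]
On a ball of fixed radius in $\mathcal Z$ we have $|p(u_*+\phi)^{p-1}-V\circ\Phi|\lesssim n_0^{-\kappa}\varrho^{-2}$. By \eqref{Ew} and Lemmas \ref{app} and \ref{right}, the right side is a contraction of a suitable such ball when $n_0$ is large. Its fixed point gives a continuous function $u=u_*+\phi$ on $\Gamma$ and a free wave $v_0$ with
\begin{equation}\label{sol}
u=v_0+E(u^p),\qquad u\approx\varrho^{-a},\qquad\|\vec v_0(0)\|_\HH=o(1).
\end{equation}

\emph{Step 2: integrals of $\varrho$.} Let $\gamma_j=n(j)^\theta$. The set $B_j=\{\varrho\le e^{-j}\}$ is the ellipsoid $|L_{\chi(j)}z|\le e^{-j}$. On it $|\xi|\lesssim e^{-j}/\gamma_j$, $|\eta|\lesssim e^{-j}\gamma_j$ and $|x'|\le e^{-j}$. Its time slices have volume $O(e^{-3j}/\gamma_j)$. Since $aq=3$,
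\begin{equation}\label{Lq}
\sup_t\int\varrho^{-aq}\,dx\lesssim\sum_j\gamma_j^{-1}\lesssim n_0^{1-\theta}.
\end{equation}
Next, $\int\varrho^{-a-2}dt\lesssim\sum_je^{j(1+a)}\gamma_j^{-1}1_{S_j}$, where $S_j$ is the spatial projection of $B_j$ and $|S_j|\lesssim e^{-3j}\gamma_j$. The coefficients increase geometrically, so the sum is comparable to its largest term. With $q_1=3/(1+a)>2$,
\begin{equation}\label{Lq1}
\Big\|\int\varrho^{-a-2}\,dt\Big\|_{L^{q_1}}^{q_1}\lesssim\sum_j\gamma_j^{1-q_1}<\infty .
\end{equation}
Finally, $B_j\cap\{t<0\}$ has volume $ce^{-4j}$, and $u^{4m}\approx\varrho^{-4}\ge e^{4j}$ on it. These sets shrink to the origin as $j\to\infty$. Hence
\begin{equation}\label{div}
u\notin L^{4m}\big((-1,0)\times B(0,1)\big).
\end{equation}

\emph{Step 3: the data.} We now fix $n_0$ large, depending on $\eps$, and take $t=-1$ as the initial time. Below, $b<a$ is arbitrarily close to $a$. For $t\le-1$ we have $u\lesssim_{n_0,b}|z|^{-b}$. By Lemma \ref{E} ii), $E(u^p)\in\WW^{1,b}$, and so $v_0\in\WW^{0,b}$. Since $v_0$ is bounded in $H^{s_p}$ on unit balls, interpolation gives $v_0,u\in\WW^{1,b(1-1/s_p)}$. A second use of the lemma gives $E(u^p)\in\WW^{2,b(1-1/s_p)}$. The corresponding bounds hold for $\partial_tE(u^p)$. Interpolating again, the data of $E(u^p)$ at $t=-1$ have norm $O(\jb x^{-b/s_p})$ in $(H^{s_p}\times H^{s_p-1})(B(x,1))$. As $s_p<3/2$, we can take $bq/s_p>2$.

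Let $\varphi_R(x)=\varphi(|x|-R)$, where $\varphi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\bar u$ be the solution of \eqref{w} with data $\varphi_R\vec u(-1)\in\HH$ at $t=-1$, and let $\bar T$ be its final time. Cover the shell $R-4\le|x|\le R+2$ by $O(R^2)$ balls $B(x_i,1)$ with bounded overlap. Multiply the data by a translate of a fixed bump function, equal to $1$ on $B(x_i,2)$, and call the $\HH$ norm of the result $\eps_i$. Then
\[
\sum_i\eps_i^q\le C\|\vec v_0(0)\|_\HH^q+C(n_0)R^{2-bq/s_p}.
\]
For the first term we used that the high frequencies of $\vec v_0(-1)$ have square summable local norms, while its low frequencies lie in $W^{2,q}$. The right side is as small as we wish if $n_0$, and then $R$, are large. So the localized data have small global solutions $u_i$.

By Remark \ref{fsp}, for $-1\le t<\min(0,\bar T)$,
\[
\bar u=u\ \text{ on }|x|\le R-1,\qquad\bar u=u_i\ \text{ on }B(x_i,1),\qquad\bar u=0\ \text{ on }|x|\ge R+2 .
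\]
Theorem \ref{lwp} gives $\bar T\ge0$, and \eqref{div} gives $\bar T=0$. By \eqref{sol} and \eqref{Lq},
\[
\|\bar u(t)\|_{L^q}^q\le Cn_0^{1-\theta}+C\sum_i\eps_i^q\le\eps^q .
\]

\emph{Step 4: the time derivative.} Let $\psi=\varphi_{R-3}$ and $F=1_{(-1,0)}(t)\,\psi u^p$. On the support of $1-\psi$, $\bar u$ is locally either zero or one of the $u_i$. So $(1-\psi)(\bar u,\partial_t\bar u)$ is bounded in $\HH$, and $[\Box,\psi]\bar u$ is bounded in $\dot H^{s_p-1}$. By Duhamel's formula for $\psi\bar u$, the Cauchy data of $\bar u-EF$ are bounded in $\HH\subset\LL$ on $[-1,0)$. It remains to treat $\partial_tEF=\operatorname{div}H$, where
\[
H(t)=\int_0^\infty\nabla\Delta^{-1}\cos(s\sqrt{-\Delta})F(t-s)\,ds .
\]
The kernel of $-\Delta^{-1}\cos(s\sqrt{-\Delta})$ is $1_{|x|>s}/(4\pi|x|)$. Taking its gradient and using \eqref{Ew},
\[
|H|\le EF+|x|^{-2}*\int F\,dt\lesssim\varrho^{-a}+|x|^{-2}*\int\varrho^{-a-2}\,dt .
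\]
This is bounded in $L^q$ by \eqref{Lq}, \eqref{Lq1} and the Hardy--Littlewood--Sobolev inequality, since $1/q=1/q_1-1/3$. A translation in time completes the proof.
\end{proof}

\begin{rem}\label{sharp}
Apply the cutoff of Step 3 to $U$ itself. We obtain a radial solution of the focusing equation which blows up at $t=0$ and differs from $\psi U$ by a term bounded in $\HH$. For $t<0$ we have $U\lesssim(|t|+r)^{-a}$ and $|\partial_tU|\lesssim(|t|+r)^{-a-1}$. So $\psi\partial_tU$ is the divergence of a radial field which is $O((|t|+r)^{-a})$, and $O(r^{-2})$ at infinity. This solution satisfies \eqref{weak}, and its $\LL$ norm is $O(|\log|t||^{1/q})$. Thus the rate in Theorem \ref{main} ii) is optimal for $\mu=-1$ and every $p>5$.
\end{rem}

\end{document}
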